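\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\bar\Omega}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\VV}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\ep}{\varepsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\newcommand{\tT}{\tilde T}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[GENERATED JACOBIAN EQUATIONS]{ON GLOBAL REGULARITY FOR GENERATED JACOBIAN EQUATIONS WITHOUT UNIFORM CONVEXITY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Abstract.
\medskip

We extend Trudinger's classical solvability theorem for generated Jacobian equations up to the boundary. The generating function is $C^4$ and satisfies the weak condition A3w, and the domains are convex with respect to it, but not necessarily uniformly or strictly so. Generalized solutions are globally $C^{1,\delta}$ when the densities are bounded above and below, and globally $W^{2,p}$ for every finite $p$ when the densities are also continuous. Neither result needs any smoothness of the domains. For $C^\alpha$ densities and $C^{1,\alpha}$ domains, solutions are globally $C^{2,\alpha}$. The results also improve those known in optimal transportation.

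\section{Introduction}

In \cite{T2} Trudinger obtained solutions $u\in C^3(\Om)$ of the second boundary value problem for generated Jacobian equations, for $C^{1,1}$ densities and domains which are convex with respect to the generating function. In this paper we show that such convexity already controls the solution up to the boundary, and for much rougher densities.

We first describe the equations, following \cite{T1,T2}. Let $n\ge2$ and let $\Gamma\subset\RR^n\times\RR^n\times\RR$ be a domain whose fibres $I(x,y)=\{z\mid (x,y,z)\in\Gamma\}$ are intervals. A \emph{generating function} is a function $g\in C^4(\Gamma)$ with $g_z<0$, for which we assume:
\begin{itemize}
\item[{\bf A1}:] $(y,z)\mapsto (g,g_x)(x,y,z)$ is one-to-one for each $x$.
\item[{\bf A1*}:] $x\mapsto Q(x,y,z):=-g_y/g_z$ is one-to-one for each $(y,z)$.
\item[{\bf A2}:] $E:=g_{x,y}-g_z^{-1}g_{x,z}\otimes g_y$ is invertible in $\Gamma$.
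\end{itemize}
Thus $(x,s,p)=(x,g,g_x)$ are coordinates on $\Gamma$. We write $Y(x,s,p)$ and $A(x,s,p)$ for $y$ and $g_{xx}$ in these coordinates. The weak form of the condition of Ma, Trudinger and Wang \cite{MTW} is
\begin{itemize}
\item[{\bf A3w}:] $D_{p_kp_l}A_{ij}\,\xi_i\xi_j\beta_k\beta_l\ge0$ whenever $\xi\cdot\beta=0$.
\end{itemize}
The dual generating function $g^*$ is defined by $g(x,y,g^*(x,y,s))=s$. It satisfies the same four conditions with $x$ and $y$ interchanged \cite{T1}. We put $P(x,y,s)=g_x(x,y,g^*(x,y,s))$.

Let $\Om,\Om^*$ be bounded domains carrying positive densities $f,f^*$, with
\begin{equation}\label{dens}
f,1/f\in L^\infty(\Om),\qquad f^*,1/f^*\in L^\infty(\Om^*),\qquad \int_\Om f=\int_{\Om^*}f^*.
\end{equation}
Writing $Tu=Y(\cdot,u,Du)$, the \emph{second boundary value problem} is
\begin{equation}\label{bvp}
\det[D^2u-A(\cdot,u,Du)]=|\det E|\,\frac{f}{f^*\circ Tu},\qquad Tu(\Om)=\Om^*.
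\end{equation}
A $C^2$ solution is \emph{elliptic} if $D^2u-A>0$. A function $u\in C^0(\bO)$ is \emph{$g$-convex} if at each $x\in\Om$ it is touched by a function $g(\cdot,y,z)$ lying below it in $\Om$. The set of such $y$ is again denoted by $Tu(x)$. A $g$-convex $u$ is a \emph{generalized solution} of \eqref{bvp} if $\int_{Tu(F)\cap\Om^*}f^*=\int_Ff$ for all Borel sets $F\subset\Om$.

Our domain condition refers to an open interval $J$ such that $g^*$ is defined on $\bO\times\bO^*\times J$.
\begin{itemize}
\item[{\bf C}:] For $x\in\bO$ and $s\in J$, the set $P(x,\Om^*,s)$ is convex. For $y\in\bO^*$ and $z\in g^*(\bO,y,J)$, we have $\bO\times\{(y,z)\}\subset\Gamma$ and the set $Q(\Om,y,z)$ is convex.
\end{itemize}
These are the $g^*$-convexity and $g$-convexity hypotheses of \cite[Theorem 1.1]{T2}, with the parameters ranging over the closed domains.

\begin{thm}\label{main}
Let $g$ satisfy A1, A1*, A2 and A3w, let $\Om,\Om^*$ satisfy C, and let $f,f^*$ satisfy \eqref{dens}. Let $u$ be any generalized solution of \eqref{bvp} with $u(\bO)\subset J$.

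(i) For some $\delta>0$ we have $u\in C^{1,\delta}(\bO)$, and $Tu$ is a homeomorphism from $\bO$ onto $\bO^*$ with $C^\delta$ inverse.

(ii) If $f\in C^0(\bO)$ and $f^*\in C^0(\bO^*)$, then $u\in W^{2,p}(\Om)\cap C^{1,\beta}(\bO)$ for all $p<\infty$ and $\beta<1$.

(iii) If $f\in C^\alpha(\bO)$ and $f^*\in C^\alpha(\bO^*)$, where $0<\alpha<1$, then $u\in C^{2,\alpha}_{\rm loc}(\Om)$ and $u$ is elliptic. If also $\partial\Om,\partial\Om^*\in C^{1,\alpha}$, then $u\in C^{2,\alpha}(\bO)$ and $Tu$ is a $C^{1,\alpha}$ diffeomorphism from $\bO$ onto $\bO^*$.
\end{thm}

For existence one adds condition A5 of \cite{T2}, which gives a bound $|g_x|\le K_0$ for $x\in\bO$, $y\in\bO^*$ and $m_0<g<M_0$. Let $K_1$ be $K_0$ times the diameter of $\Om$, measured along paths in $\Om$. By \cite[Theorem 3.1]{T2}, if $x_0\in\Om$ and $m_0+K_1<u_0<M_0-K_1$, there is a generalized solution with $u(x_0)=u_0$. The gradient bound gives $|u-u_0|\le K_1$, and we obtain the following consequence.

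\begin{cor}
Let $g$ satisfy A1, A1*, A2, A3w and A5, and let $x_0,u_0$ be as above. Suppose that $\Om,\Om^*$ are $C^{1,\alpha}$ domains satisfying C with $J\supset[u_0-K_1,u_0+K_1]$, and that $f\in C^\alpha(\bO)$, $f^*\in C^\alpha(\bO^*)$ satisfy \eqref{dens}. Then \eqref{bvp} has a $g$-convex elliptic solution $u\in C^{2,\alpha}(\bO)$ with $u(x_0)=u_0$.
\end{cor}

Condition A3w cannot be dropped, by Loeper \cite{Lo}, nor can convexity of the target \cite{MTW}. In (ii) one cannot take $\beta=1$, even for $g=x\cdot y-z$, constant densities and planar polygons \cite{CT}.

Let us compare Theorem \ref{main} with earlier work. For $g=x\cdot y-z$, part (i) is due to Caffarelli \cite{C2}. Global $C^{2,\alpha}$ regularity in that case was proved by Caffarelli \cite{C3} for uniformly convex domains, by Chen, Liu and Wang \cite{CLW} for convex $C^{1,1}$ domains, and by Collins and Tong \cite{CT} for convex $C^{1,\alpha}$ domains. Part (ii) is in \cite{CT} for Dini densities, and its extension to continuous densities is credited in \cite{CFT} to Chen, Li and Wang.

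In optimal transportation, where $g=-c(x,y)-z$, two recent results are the closest to ours. Hong and Wang \cite{HW} prove (iii) for smooth costs under the strict condition A3. Li, Wang and Wang \cite{LWW} prove global Sobolev and H\"older estimates under A3w for uniformly convex domains; we know this work through its description in \cite{JLLS}. Theorem \ref{main} needs neither strictness in A3w nor uniform convexity. For the interior theory see \cite{FKM,LTW}.

For general $g$, interior $C^{1,\delta}$ regularity is due to Guillen and Kitagawa \cite{GK}, and interior $C^{2,\alpha}$ regularity under A3 to Rankin \cite{R2}. The global results of Jiang and Trudinger \cite{JT} and Rankin \cite{R1} concern uniformly convex $C^4$ domains and $C^2$ densities.

In Section 2 we prove an engulfing inequality up to the boundary, by comparing the volumes of sections and dual sections. This gives (i). In Section 3 we adapt the monotonicity method of Collins and Tong. They work with the function $(x-x_0)\cdot(y-y_0)$, which in \cite{HW} is replaced by the normalized cost. We use instead the solution of an eikonal equation on $\Gamma$. In optimal transportation it is a multiple of the squared geodesic distance of the Kim--McCann metric \cite{KM}. The key point, Lemma \ref{hess}, is that A3w gives a one-sided bound on its second derivatives. In Section 4 we deduce (ii) and (iii).

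\section{Convexity theory}

We assume the general hypotheses of Theorem \ref{main} from now on. Fix a compact interval $J'\subset J$ containing $u(\bO)$ in its interior. The letters $C,c$ denote positive constants depending on $g$, the domains, the densities, $J'$ and the range of $u$, and $a\approx b$ means $cb\le a\le Cb$. By compactness, the mappings $P(x,\cdot,s)$ and $Q(\cdot,y,z)$ in condition C, with $J'$ in place of $J$, are uniformly bi-Lipschitz. In particular both domains are Lipschitz. For $x\in\bO$ and $y\in\bO^*$ set
\begin{gather*}
v(y)=\max_{\bO}g^*(\cdot,y,u),\qquad m_y=g(\cdot,y,v(y)),\\
G(x,y)=u(x)-m_y(x),\qquad G^*(x,y)=v(y)-g^*(x,y,u(x)).
\end{gather*}
The functions $G,G^*$ are non-negative and Lipschitz, and $G\approx G^*$.

We write $y\in T(x)$, or $x\in T^{-1}(y)$, if $G(x,y)=0$. Thus $T(x)=Tu(x)\cap\bO^*$ for $x\in\Om$. The set $T^{-1}(y)$ is never empty. Neither is $T(x)$, since the points where it is empty form a relatively open set of zero mass. Hence $u=\max_ym_y$, and $u,v$ extend to semi-convex functions near $\bO,\bO^*$. By A1 and A1*, $T$ and $T^{-1}$ are single valued at interior points of differentiability of $u$ and $v$ respectively. With \eqref{dens} it follows that
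\begin{equation}\label{mass}
\int_{T(F)}f^*=\int_Ff,\qquad \int_{T^{-1}(F^*)}f=\int_{F^*}f^*
\end{equation}
for compact $F\subset\bO$ and $F^*\subset\bO^*$.

Fix $h_0>0$ so that $u(x)\pm h_0\in J'$ and $v(y)\pm h_0\in g^*(\bO,y,J')$ for all $x,y$. Except in the proof of Lemma \ref{seg}, we use C only for $|s-u(x)|\le h_0$ and $|z-v(y)|\le h_0$. This part of C is symmetric in $u$ and $v$, so the later statements have dual versions, which we use freely.

A \emph{$(y,z)$-segment} is a curve $x_t$, $0\le t\le1$, in $\bO$ along which $Q(x_t,y,z)$ is affine in $t$. When $z=v(y)$ we call it a \emph{$y$-segment}. Dually, an \emph{$x$-segment} is a curve $y_t$ along which $P(x,y_t,u(x))$ is affine. For $h>0$ the \emph{sections} are
$$S(y,h)=\{x\in\bO\mid G(x,y)\le h\},\qquad S^*(x,h)=\{y\in\bO^*\mid G^*(x,y)\le h\}.$$
They may meet the boundary. We now state the results of this section.

\begin{lem}\label{seg}
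A $y$-segment with ends in $S(y,h)$ lies in $S(y,Ch)$. An $x$-segment with ends in $S^*(x,h)$ lies in $S^*(x,Ch)$.
\end{lem}

Let $K(y,h)$ be the convex hull of $S(y,h)$ in the coordinates $Q(\cdot,y,v(y))$. Lemma \ref{seg} and Carath\'eodory's theorem give $K(y,h)\subset S(y,Ch)$.

\begin{lem}\label{vol}
We have $|S(y,2h)|\le C|S(y,h)|$ and $|S(y,h)|\le Ch^{n/2}$. If $G(x,y)\le h$, then $|S(y,h)|\approx|S^*(x,h)|$.
\end{lem}

\begin{lem}\label{four}
For all $x_0,x_1\in\bO$ and $y_0,y_1\in\bO^*$,
$$G(x_1,y_1)\le C\,[G(x_0,y_0)+G(x_0,y_1)+G(x_1,y_0)].$$
In particular $G(x,y_0)\approx G(x_0,y)$ when $y_0\in T(x_0)$ and $y\in T(x)$.
\end{lem}

This is a global form of the engulfing property, for which see \cite{FKM,GK} in the interior.

\begin{lem}\label{decay}
There is $\delta\in(0,\frac12)$ such that, if $y_0\in T(x_0)$ and $x_t$ is a $y_0$-segment starting at $x_0$, then
\begin{equation}\label{power}
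G(x_t,y_0)\le Ct^{1/(1-\delta)}G(x_1,y_0).
\end{equation}
For $h\le1$, $S(y_0,h)$ contains a ball of radius $ch^{1-\delta}$ and has diameter at most $Ch^\delta$.
\end{lem}

The proofs rest on the differential inequality of \cite{T1,T2}, which we recall in the form needed. Write $A_p(\xi,\xi)$ for the vector with components $D_{p_k}A_{ij}\xi_i\xi_j$, and use a subscript $\beta$ for the derivative $\beta\cdot D_p$. Splitting $\beta$ into parts parallel and orthogonal to $\xi$, we obtain from A3w
\begin{equation}\label{a3}
A_{\beta\beta}(\xi,\xi)\ge-C|\xi||\beta||\xi\cdot\beta|.
\end{equation}
For fixed $(y,z)$ and any curve $x_t$, two differentiations of $g_y+g_zQ=0$ give
\begin{equation}\label{geo}
\frac{d^2}{dt^2}Q(x_t,y,z)=Q_x\big[\ddot x+A_p(\dot x,\dot x)-2g_z^{-1}(g_{xz}\cdot\dot x)\dot x\big].
\end{equation}
Now let $x_t$ be a $(y,z)$-segment, with $z\in g^*(\bO,y,J')$. Let $g_0=g(\cdot,y,z)$, $y'\in\bO^*$ and $\gamma(t)=(g_0-m_{y'})(x_t)$. Then
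\begin{equation}\label{di}
\gamma''\le C|x_1-x_0|\,(|\gamma|+|\gamma'|)\quad\text{wherever }|g_0-u|(x_t)\le h_0.
\end{equation}
To see this, put $p_0=Dg_0$ and $p_1=P(x_t,y',g_0)=Dm_{y'}+O(|\gamma|)$. By \eqref{geo}, up to terms bounded by the right side of \eqref{di}, $\gamma''$ equals
$$-\big[A(x_t,g_0,p_1)-A(x_t,g_0,p_0)-(p_1-p_0)\cdot A_p(x_t,g_0,p_0)\big](\dot x,\dot x).$$
The segment $[p_0,p_1]$ lies in $P(x_t,\bO^*,g_0)$ by C, so Taylor's formula and \eqref{a3} give \eqref{di}.

We also need two facts about $C^2$ functions on $[0,1]$. First, if $\gamma>0$ and $\gamma''\le\kappa(\gamma+|\gamma'|)$, then with $L=\kappa+1$,
\begin{equation}\label{ode1}
-L-\frac1{1-t}\le\frac{\gamma'}{\gamma}\le L+\frac1t,\qquad\text{so that}\quad\gamma(t)\ge(1-t)e^{-Lt}\gamma(0).
\end{equation}
Indeed $\lambda=\gamma'/\gamma-L$ satisfies $\lambda'\le-\lambda^2$ where it is positive, whence $\lambda\le1/t$. The lower bound follows by reversing $t$. Second, if $\gamma''\le\kappa(|\gamma|+|\gamma'|)+a$, with $a\ge0$ and $\kappa$ small, then
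\begin{equation}\label{ode2}
\gamma(1)\le c_0\gamma(0)+c_1\gamma'(0)+a\quad\text{for some } c_0,c_1=1+O(\kappa).
\end{equation}
For this, write the hypothesis as $\gamma''-b_1\gamma'-b_0\gamma\le a$, with $|b_i|\le\kappa$, and use variation of constants. The kernel is $(1-t)(1+O(\kappa))\ge0$.

\medskip
\noindent{\bf Proof of Lemma \ref{seg}.} We may assume that $h$ is small. We first show that for $z\in g^*(\bO,y,J')$, the inequality $u\le g(\cdot,y,z)$ holds along a $(y,z)$-segment if it holds at the ends. Suppose not. Keeping the ends fixed, decrease $z$ to the first value $z'$ for which $u\le g(\cdot,y,z')$ along the $(y,z')$-segment. This happens at the latest when $z'=\min_{\bO}g^*(\cdot,y,u)$, so C applies throughout. The inequality is now strict at the ends, and equality holds at some interior point $x_t$. For $y'\in T(x_t)$, the function $\gamma=g(\cdot,y,z')-m_{y'}$ is non-negative along the segment and vanishes at $t$. Near each of its zeros \eqref{di} holds, so its zero set is open, by \eqref{ode2} on short intervals. This contradicts strictness at the ends.

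Taking $z=v(y)-Ch$ proves the first assertion, because the $(y,z)$-segment and the $y$-segment with the same ends are within $O(h)$ of each other.

Next let $y$ lie on the $x$-segment joining $y_0,y_1\in S^*(x,h)$. Put $z=g^*(x,y,u(x))$ and $g_0=g(\cdot,y,z)$, and choose $x'\in T^{-1}(y)$. Then $g_0(x)=u(x)$ and $(g_0-u)(x')\ge cG^*(x,y)$. By the first step, along the $(y,z)$-segment from $x$ to $x'$ we have
$$\gamma_i:=g_0-m_{y_i}\ge g_0-u\ge0,\qquad i=0,1.$$
Also $\gamma_i(0)\le Ch$. Since $Dg_0(x)$ is within $Ch$ of a convex combination of the vectors $Dm_{y_i}(x)$, one index $i$ has $\gamma_i'(0)\le Ch$. Inequality \eqref{di} holds as long as $\gamma_i\le h_0$, so Gronwall's inequality for $\gamma_i+(\gamma_i')^+$ gives $\gamma_i\le Ch$ on $[0,1]$. At $t=1$ this yields $G^*(x,y)\le Ch$.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{vol}.} Let $x_t$ be a $y$-segment with ends in $S(y,h)$, and let $y'\in\bO^*$. By Lemma \ref{seg}, for a suitable constant $C_0$ the function
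$$\gamma=C_0h+(m_y-m_{y'})(x_t)=C_0h-G(x_t,y)+G(x_t,y')$$
is comparable to $h+G(x_t,y')$. It satisfies $\gamma''\le C(\gamma+|\gamma'|)$, by \eqref{di} if $h$ is small and trivially otherwise. From \eqref{ode1},
\begin{gather}
G(x_0,y')\le\frac C{1-t}\,[h+G(x_t,y')],\label{har}\\
|D(m_{y'}-m_y)(x_{1/2})\cdot\dot x_{1/2}|\le C[h+G(x_{1/2},y')].\label{grad}
\end{gather}

If $G(x_0,y)=0$ and $y'\in T(x_t)$, then $\gamma(0)\ge C_0h$ and $\gamma(t)=C_0h-G(x_t,y)$. So \eqref{ode1} gives $G(x_t,y)\le Cth$. A homothety of fixed ratio in the coordinates $Q(\cdot,y,v(y))$ therefore maps $S(y,2h)$ into $S(y,h)$. This proves the doubling inequality.

If $G(x,y)\le h$, let $F$ be the set of midpoints of the $y$-segments from $x$ to points of $S(y,h)$. Then $|F|\ge c|S(y,h)|$, and $T(F)\subset S^*(x,Ch)$ by \eqref{har}. By \eqref{mass} and doubling, $|S(y,h)|\le C|S^*(x,h)|$. The reverse inequality is dual.

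Finally let $\bar x$ correspond to the centre of the John ellipsoid of $K(y,h)$. Apply \eqref{grad} to the diameters of this ellipsoid, with $y'\in S^*(\bar x,h)$. As $Dm_{y'}(\bar x)=P(\bar x,y',u(\bar x))+O(h)$, the set $P(\bar x,S^*(\bar x,h),u(\bar x))$ lies in an ellipsoid of volume $Ch^n/|K(y,h)|$. Since $|S^*(\bar x,h)|\approx|S(y,h)|$, we obtain $|S(y,h)|^2\le Ch^n$.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{four}.} Let $h>0$ bound the three terms on the right. Let $\bar y$ be the midpoint of the $x_0$-segment from $y_0$ to $y_1$, and put $F=S(\bar y,h)$. By Lemmas \ref{seg} and \ref{vol},
$$|F|\approx|S^*(x_0,h)|\approx|S(y_0,h)|.$$
The dual of \eqref{har}, applied from each end, gives $G(\cdot,y_0)+G(\cdot,y_1)\le Ch$ on $F$. Thus $F$ occupies a fixed proportion of the convex set $K=K(y_0,Ch)$, which contains $x_1$. It must therefore meet the image of $K$ under the homothety with centre $x_1$ and ratio $1-c$. So some $y_0$-segment in $K$, starting at $x_1$, reaches $F$ at time $1-c$. Now \eqref{har} with $y'=y_1$ gives $G(x_1,y_1)\le Ch$.\qed

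\medskip
\noindent{\bf Proof of Lemma \ref{decay}.} By Lemma \ref{seg}, it suffices to prove \eqref{power} for segments shorter than a small fixed length. Let $U(t)=G(x_t,y_0)$ be differentiable at $t$, and let $y\in T(x_t)$. The function $\gamma(\tau)=(m_{y_0}-m_y)(x_{t(1-\tau)})$ satisfies
$$\gamma(0)=-U(t),\qquad\gamma'(0)=tU'(t),\qquad\gamma(1)=G(x_0,y)\ge cU(t),$$
the last by Lemma \ref{four}. Hence \eqref{di} and \eqref{ode2} give $tU'\ge(1+c/2)U$, and \eqref{power} follows by integration.

Put $r=h^{1-\delta}$. Contracting a fixed ball in $\Om$ towards $x_0$, we find from \eqref{power} a ball of radius $cr$ in $S(y_0,h)$. Dually, $S^*(x_0,h)$ contains a ball $B$ of radius $cr$ within distance $Cr$ of $y_0$. For $x\in S(y_0,h)$, the function
$$\Phi=g^*(x,\cdot,u(x))-g^*(x_0,\cdot,u(x_0))=G^*(x_0,\cdot)-G^*(x,\cdot)$$
is $O(h)$ on $B$, by Lemma \ref{four}, and has bounded second derivatives. Hence $|D\Phi(y_0)|\le C(h/r+r)\le Ch^\delta$. But
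$$D\Phi(y_0)=Q(x,y_0,v(y_0))-Q(x_0,y_0,v(y_0))+O(h),$$
and so $|x-x_0|\le Ch^\delta$.\qed

\medskip
We can now prove Theorem \ref{main}(i). By Lemma \ref{decay} and its dual, $T$ and $T^{-1}$ are single valued. Since $Tx_0\in S^*(x,C|x-x_0|)$, we have $|Tx-Tx_0|\le C|x-x_0|^\delta$, and likewise for $T^{-1}$. As $Du=P(\cdot,T,u)$ almost everywhere, $u\in C^{1,\delta}(\bO)$.

We record some consequences for the matrix valued measure
$$w=D^2u-A(\cdot,u,Du)\,dx$$
on $\Om$ and its dual $w^*$. Both are non-negative. Let $w_a,w_a^*$ be the densities of their absolutely continuous parts. By Aleksandrov's theorem and \eqref{mass}, for almost every $x$ the mappings $T$ and $T^{-1}$ are differentiable at $x$ and $Tx$ respectively, and
\begin{equation}\label{ae}
DT=E^{-1}w_a,\qquad|\det DT|=\frac f{f^*\circ T},\qquad w_a^*\circ T=\frac{E^tw_a^{-1}E}{|g_z|}.
\end{equation}
If $K\subset\bO$ is convex in one of the coordinate systems $Q(\cdot,y,v(y))$, the divergence theorem gives
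\begin{equation}\label{trace}
\tr w(\operatorname{int}K)\le C|K|+\mathcal H^{n-1}(\partial K)\operatorname*{osc}_KDu.
\end{equation}
The perimeter of a convex body is at most $n$ times its volume divided by its inradius. Hence Lemma \ref{decay} gives
\begin{equation}\label{per}
\mathcal H^{n-1}(\partial K)+\tr w(\operatorname{int}K)\le Ch^{\delta-1}|K|\quad\text{for }K=K(y,h),\ h\le1.
\end{equation}

\section{A monotonicity inequality}

Fix $x_0\in\bO$, $y_0=Tx_0$ and $z_0=v(y_0)$. Multiplying $z$ by a constant, we arrange that $g_z=-1$ at $X_0=(x_0,y_0,z_0)$. We work in a small neighbourhood of $X_0$ in $\Gamma$ and write $r=|x-x_0|+|y-y_0|$. By compactness, the size of this neighbourhood and all constants and moduli of continuity below are uniform in $x_0$.

In the coordinates $(x,s,p)$, differentiation in $x_i$ at fixed $(y,z)$ is the vector field $\DD_i=\partial_{x_i}+p_i\partial_s+A_{ij}\partial_{p_j}$. We shall solve
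\begin{equation}\label{eik}
\xi\cdot\eta=k\psi,\qquad\text{where }\ \xi=\psi_p,\quad\eta=\DD\psi,
\end{equation}
with $k=1$. The corresponding vectors in the dual coordinates $(y,z,Q)$ are
\begin{equation}\label{dualxi}
\xi^*=|g_z|E^{-1}\eta,\qquad\eta^*=E^t\xi,
\end{equation}
so the same function $\psi$ solves the dual equation with $k=|g_z|$. To cover both cases, we allow $k$ to be any positive $C^3$ function with $k(X_0)=1$.

For a covector $\pi=(\pi_x,\pi_s,\pi_p)$ put $H=k^{-1}\pi_p\cdot(\pi_x+p\pi_s+A\pi_p)$. This is a $C^2$ Hamiltonian, quadratic in $\pi$. Consider its trajectories $(X(t),\pi(t))$, $0\le t\le1$, which start on the line $\ell=\{x=x_0,\ y=y_0\}$ with a small covector annihilating the tangent to $\ell$. Hamilton's equations give
\begin{equation}\label{ham}
\begin{gathered}
k\dot x=\pi_p,\qquad\dot s=p\cdot\dot x,\qquad E\dot y=\dot p-A\dot x=k^{-1}\pi(\DD),\\
\ddot x=-A_p(\dot x,\dot x)+\lambda\dot x+O(|H|),\qquad\lambda=O(|\pi|).
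\end{gathered}
\end{equation}
The mapping from the initial data to $X(1)$ is $C^1$. By the first line of \eqref{ham}, its differential at the zero covector is invertible. It is therefore a local diffeomorphism, with $|\pi|\approx r$, and we define $\psi(X(1))=H$.

The action $\int_0^1(\pi\cdot\dot X-H)\,dt$ also equals $H$. Its first variation gives $d\psi(X(1))=\pi(1)$, the term at $t=0$ vanishing by our choice of $\pi(0)$. Hence $\psi\in C^2$ and \eqref{eik} holds. By homogeneity,
$$\psi(X(t))=t^2H,\qquad d\psi(X(t))=t\pi(t),\qquad kt\dot X=\VV:=\xi\cdot\DD+\eta\cdot\partial_p.$$
Since $|H|\le Cr|\dot x|$, we have $|\ddot x|\le Cr|\dot x|$, and dually $|\ddot y|\le Cr|\dot y|$. Consequently
\begin{equation}\label{xi}
\xi=k(x-x_0)+O(r|x-x_0|),\qquad\eta=kE(y-y_0)+O(r|y-y_0|).
\end{equation}
In particular $\psi=0$ where $x=x_0$ or $y=y_0$, and $\DD\xi$ and $\eta_p$ equal the identity at $X_0$.

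We need three properties of $\psi$. For $x\in\bO$ near $x_0$, write $\Psi(x)$ for the value of $\psi$ at the point $(x,Tx,v(Tx))$ of $\Gamma$.

\begin{lem}\label{hess}
The matrix $\sB=\psi_{pp}$ satisfies
$$\sB(\beta,\beta)\le C\big(|\beta||\xi\cdot\beta|+|\psi||\beta|^2\big)\quad\text{for all }\beta\in\RR^n.$$
\end{lem}

\begin{lem}\label{comp}
We have $\Psi\ge cG(\cdot,y_0)$. If $h$ is small and $x$ is the midpoint of a $y_0$-segment from $x_0$ to a point of $S(y_0,h)$, then $\Psi(x)\le Ch$.
\end{lem}

\begin{lem}\label{out}
If $\partial\Om$ has an outer unit normal $\nu$ at $x$, then $\xi\cdot\nu\ge-C\Psi(x)$ at $(x,Tx,v(Tx))$.
\end{lem}

These will yield the main estimate of the section.

\begin{lem}\label{diam}
If $f\in C^0(\bO)$ and $f^*\in C^0(\bO^*)$, then for every $\ep>0$,
$$\diam S(y_0,h)+\diam S^*(x_0,h)\le C_\ep h^{1/2-\ep},\qquad 0<h\le1.$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{hess}.} Define a matrix $\sM$ by $\sM\beta=\eta_\beta+A_\beta\xi$. It is close to the identity near $X_0$. We have
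$$\eta_\beta=\DD\psi_\beta+\psi_s\beta+A_\beta\xi,\qquad\eta_{\beta\beta}=\DD\psi_{\beta\beta}+2\psi_{s\beta}\beta+2A_\beta\sB\beta+A_{\beta\beta}\xi.$$
Differentiating \eqref{eik} once and twice in the direction $\beta$, we obtain
\begin{align}
\VV\xi\cdot\beta+\xi\cdot\sM\beta&=(2k-\psi_s)\,\xi\cdot\beta+2k_\beta\psi-\sB(\beta,\eta),\label{r1}\\
(\VV\sB)(\beta,\beta)+2\sB(\beta,\sM\beta)&=k\sB(\beta,\beta)-A_{\beta\beta}(\xi,\xi)\label{r2}\\
&\qquad+2(k_\beta-\psi_{s\beta})\,\xi\cdot\beta+k_{\beta\beta}\psi.\notag
\end{align}
The second identity is valid although $\psi$ is only $C^2$. Indeed the graph of $d\psi$ is invariant under the flow of the $C^1$ field $(H_\pi,\pi-H_X)$, so its tangent planes move by the linearized flow. Thus $D^2\psi$ is $C^1$ along $X(t)$ for $t>0$ and satisfies the Riccati equation, which is the identity given by formal differentiation.

Fix a trajectory. Since $\sB=0$ where $x=x_0$, we may assume $\xi\ne0$ for $t>0$. Then $|\xi(X(t))|\approx t|\xi(X(1))|$, and $\sB=0$ at $t=0$.

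First maximize $|\sB(\beta,\beta)|$ over $t$ and unit vectors $\beta$. At a positive maximum, $\sB\beta=\mu\beta$ and $\mu\,(\VV\sB)(\beta,\beta)\ge0$. As $|\psi|\le C|\xi|$, \eqref{r2} gives $(2\beta\cdot\sM\beta-k)|\mu|\le C|\xi|$. The trajectory being arbitrary, we conclude that everywhere
\begin{equation}\label{rough}
|\sB|\le C|\xi|.
\end{equation}

Next maximize $\sB(\beta,\beta)$ over $t\in(0,1]$ and unit vectors $\beta\perp\xi(X(t))$. If the supremum $\mu$ is positive, it is attained. There $\sB\beta=\mu\beta+b\xi$, with $|b|\le C$ by \eqref{rough}, so that
$$\sB(\beta,\eta)=\mu\,\beta\cdot\eta+bk\psi=O(r\mu+|\psi|).$$
By \eqref{r1} we can extend $\beta$ along the trajectory, keeping it orthogonal to $\xi$, so that at the maximum point
$$\VV\beta=\sM\beta+\sigma\xi/|\xi|^2,\qquad\sigma=O(r\mu+|\psi|).$$
The function $\sB(\beta,\beta)-\mu|\beta|^2$ is non-positive and vanishes at this point, so its derivative from the left is non-negative. By \eqref{r2} and A3w,
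$$0\le\VV\big[\sB(\beta,\beta)-\mu|\beta|^2\big]\le(k-2\beta\cdot\sM\beta)\mu+2b\sigma+C|\psi|\le-\frac\mu2+C|\psi|.$$
Hence $\mu\le C|\psi(X(1))|$, which proves the lemma for $\beta\perp\xi$. The general case follows by splitting $\beta$ and using \eqref{rough}.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{comp}.} We may assume $x\ne x_0$. Let $y=Tx$, and let the trajectory ending at $(x,y,v(y))$ start at $(x_0,y_0,z')$. Put $\hat g=g(\cdot,y_0,z')$ and $U(t)=s(t)-\hat g(x(t))$. Then $U'=(p-D\hat g)\cdot\dot x$ and $U(0)=U'(0)=0$. By \eqref{ham},
\begin{align*}
U''={}&\big[A(x,s,p)-A(x,\hat g,D\hat g)-(p-D\hat g)\cdot A_p(x,s,p)\big](\dot x,\dot x)\\
&+H/k+\lambda U'+O(r|H|).
\end{align*}
Taylor's formula and \eqref{a3} give $U''\le Cr(|U|+|U'|)+2H^+$. So \eqref{ode2} and the dual argument yield
$$u(x)-g(x,y_0,z')\le2H^+,\qquad v(y)-g^*(x_0,y,s')\le2H^+,$$
where $s'=g(x_0,y_0,z')$. If $z'\ge z_0$, the first inequality gives $G(x,y_0)\le2H^+$. If $z'\le z_0$, then $s'\ge u(x_0)$ and the second gives $G^*(x_0,y)\le2H^+$. By Lemma \ref{four}, in either case $0<G(x,y_0)\le CH^+$. Since $H=\Psi(x)$, this is the first assertion.

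Now let $x=x_{1/2}$ be a midpoint as in the statement. Consider $\hat X=(x,y_0,\hat z)$, where $\hat z=g^*(x,y_0,u(x))=z_0+O(h)$. Its $(x,s,p)$ coordinates are $(x,u(x),\hat p)$, with $\hat p=Dm_{y_0}(x)+O(h)$. On the trajectory ending at $\hat X$ we have $\dot y=0$, hence $H=0$ and $\dot z=0$. By \eqref{ham} and \eqref{geo}, this trajectory is a reparametrized $(y_0,\hat z)$-segment from $x_0$ to $x$. Therefore $\xi(\hat X)=b\,\dot x_{1/2}+O(h)$ with $|b|\le C$. As $Du(x)=Dm_y(x)$, \eqref{grad} gives
$$|\xi(\hat X)\cdot(Du(x)-\hat p)|\le Ch.$$
So $\gamma(t)=\psi\big(x,u(x),\hat p+t(Du(x)-\hat p)\big)$ has $\gamma(0)=0$ and $|\gamma'(0)|\le Ch$. By Lemma \ref{hess}, $\gamma''\le Cr(|\gamma|+|\gamma'|)$, and \eqref{ode2} gives $\Psi(x)=\gamma(1)\le Ch$.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{out}.} Along the trajectory ending at $(x,Tx,v(Tx))$ we have $H=\Psi(x)\ge0$. Put
$$d(t)=\dist(x(t),\bO),\qquad d^*(t)=\dist(y(t),\bO^*),\qquad\mu=\max(d+d^*).$$
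Both $d$ and $d^*$ vanish at $t=0$ and $t=1$. Suppose that $a>0$ and that $d-at(1-t)$ has a positive maximum, at $t_1$. Let $\bar x\in\bO$ and $\bar y\in\bO^*$ be nearest to $x(t_1)$ and $y(t_1)$, and let $\bar z=z(t_1)$.

In the coordinates $Q(\cdot,\bar y,\bar z)$ the set $\bO$ is convex. Let $\Pi$ be the hypersurface through $\bar x$ which is a hyperplane in these coordinates and is orthogonal to $x(t_1)-\bar x$ at $\bar x$. It supports $\bO$. The signed distance $\tilde d$ to $\Pi$ is bounded in $C^3$ near $\bar x$, and $\tilde d(x(t))\le d(t)$, with equality at $t_1$. By \eqref{geo}, for vectors $\tau$ tangent to $\Pi$ at $\bar x$,
$$D^2\tilde d(\tau,\tau)=D\tilde d\cdot A_p(\tau,\tau)\quad\text{at }(\bar x,\bar y,\bar z).$$
This point is within $\mu$ of $X(t_1)$. Splitting $\dot x$ into tangential and normal parts and using \eqref{ham}, we see that $\gamma(t)=\tilde d(x(t))$ satisfies
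$$|\gamma''(t_1)|\le C\big(r^2\mu+r|\gamma'(t_1)|+H\big).$$
But $|\gamma'(t_1)|\le a$ and $\gamma''(t_1)\le-2a$. Since $r$ is small, $a\le C(r^2\mu+H)$.

It follows that $d\le C(r^2\mu+H)\,t(1-t)$, and the same holds for $d^*$. Hence $\mu\le CH$ and $d(t)\le CH(1-t)$. Letting $t\to1$ gives $\dot x(1)\cdot\nu\ge-CH$.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{diam}.} Here $o(1)$ refers to $h\to0$. Define near $x_0$
$$\phi=\big[(1-\Psi/h)^+\big]^2,\qquad\phi_1=\frac2h(1-\Psi/h)^+,\qquad\rho=|x-x_0|.$$
By Lemma \ref{comp}, $\phi$ and $\phi_1$ are supported in the interior, relative to $\bO$, of $K=K(y_0,Ch)$. We extend them by zero. Put $R=\diam K$ and
$$V(h)=\int_\Om\phi,\qquad W(h)=\int_\Om\rho\phi,$$
so that $hV'=\int\phi_1\Psi$ and $hW'=\int\rho\phi_1\Psi$. By Lemmas \ref{comp} and \ref{vol}, $\phi\ge\frac14$ on a fixed proportion of $K$. By convexity, a ball of radius $tR$ contains at most a proportion $Ct$ of $K$. Therefore
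\begin{equation}\label{VW}
V\approx|K|\le Ch^{n/2},\qquad W\approx RV,\qquad hV'\le CV.
\end{equation}

Let $\theta\ge0$ be small and $\zeta=1-\theta\rho V/W$, so that $1-C\theta\le\zeta\le1$ on $K$. We evaluate $\xi,\eta,\sB$ at $(x,u(x),Du(x))$. Since $Du$ is continuous and of bounded variation, the chain rule \cite[Theorem 3.96]{AFP} and \eqref{eik} give, as measures,
$$\operatorname{div}(\zeta\phi\,\xi)=\phi\,(\xi\cdot D\zeta+\zeta\DD_i\xi_i)\,dx+\zeta\phi\tr(\sB w)-\zeta\phi_1\big(k\Psi\,dx+w(\xi,\xi)\big).$$
We integrate over $\Om$. By Lemma \ref{out} and \eqref{per}, the integral of the left side is at least $-Ch^\delta V$. By \eqref{xi}, the first term on the right has integral $(n-(n+1)\theta+o(1))V$. For the second, Lemma \ref{hess}, Cauchy's inequality and $\phi\le h\phi_1$ give
$$\phi\tr(\sB w)\le Ch^{1-\delta/2}\phi\tr w+Ch^{\delta/2}\phi_1w(\xi,\xi).$$
By \eqref{per} the first of these terms has integral at most $Ch^{\delta/2}V$. The other is absorbed by $-\zeta\phi_1w(\xi,\xi)$. Discarding the singular part of $w$, we arrive at
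\begin{equation}\label{prim}
\int_\Om\zeta\phi_1(\Psi+a)\,dx\le\big(n-(n+1)\theta+o(1)\big)V,\qquad a=w_a(\xi,\xi).
\end{equation}

Now perform the dual calculation on $\Om^*$, with $\theta=0$, and change variables by $y=Tx$. By continuity of the densities, the Jacobian on $K$ is constant up to a factor $1+o(1)$. Thus
\begin{equation}\label{dual}
\int_\Om\phi_1(\Psi+a^*)\,dx\le(n+o(1))V,\qquad a^*=w_a^*(\xi^*,\xi^*).
\end{equation}
By \eqref{ae} and \eqref{dualxi}, $a^*=|g_z|\,w_a^{-1}(\eta,\eta)$. Hence $aa^*\ge|g_z|(\xi\cdot\eta)^2=(1+o(1))\Psi^2$, and
$$\zeta(\Psi+a)+\Psi+a^*\ge\big[(1+\sqrt\zeta)^2-o(1)\big]\Psi\ge\big[4-2\theta\rho V/W-C\theta^2-o(1)\big]\Psi.$$
Fix $\theta>0$ and add \eqref{prim} and \eqref{dual}. For $h\le h(\theta)$ we obtain the monotonicity inequality
$$4\,\frac{hV'}V-2\theta\,\frac{hW'}W\le2n-(n+1)\theta+C\theta^2.$$
At $h(\theta)$, $V$ is bounded below by Lemma \ref{decay}. Integration therefore gives
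$$V^4W^{-2\theta}\ge c_\theta h^{2n-(n+1)\theta+C\theta^2}.$$
By \eqref{VW}, the left side is at most $Ch^{2n-n\theta}R^{-2\theta}$. Hence $R\le C_\theta h^{1/2-C\theta}$. The estimate for $S^*$ is dual.\qed

\medskip
If $y=Tx$, then
$$G(x,y_0)\le(m_y-m_{y_0})(x)-(m_y-m_{y_0})(x_0)\le C|x-x_0||y-y_0|.$$
Lemmas \ref{four} and \ref{diam} now give $|y-y_0|\le C_\ep(|x-x_0||y-y_0|)^{1/2-\ep}$. So for continuous densities and every $\beta<1$,
\begin{equation}\label{beta}
T,\,T^{-1}\in C^\beta,\qquad u\in C^{1,\beta}(\bO),\qquad G(x,y_0)\le C_\beta|x-x_0|^{1+\beta}.
\end{equation}

\section{Second derivative regularity}

\noindent{\bf 4.1 Rescaling.} We now assume that $f,f^*$ are continuous on the closed domains. With $X_0$ normalized as in Section 3, let $E_0=E(X_0)$. A \emph{frame} at $x_0$ consists of a number $r>0$ and a matrix $\Lambda$ with
\begin{equation}\label{det}
(\det\Lambda)^2\,|\det E_0|\,f(x_0)=f^*(y_0).
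\end{equation}
We put $M=|\Lambda|+|\Lambda^{-1}|$ and rescale by
\begin{gather*}
x=x_0+r\Lambda\tilde x,\qquad y=y_0+rE_0^{-1}\Lambda^{-t}\tilde y,\\
\tu(\tilde x)=r^{-2}G(x,y_0),\qquad\tv(\tilde y)=r^{-2}G^*(x_0,y).
\end{gather*}
Let $\tT$ be the rescaled mapping, and let $\tilde w$ be the rescaled measure, whose density is $\Lambda^tw_a\Lambda$. With $\varrho=|x-x_0|+|y-y_0|$, Taylor expansion of $g$ gives
\begin{equation}\label{tay}
G(x,y)=G(x,y_0)+(1+O(\varrho))G^*(x_0,y)-(x-x_0)\cdot E_0(y-y_0)+O(\varrho^3).
\end{equation}
When $y=Tx$ it follows that $G^*(x_0,y)=O(\varrho^2)$, and then
$$D_xG(x,y_0)=E_0(y-y_0)+O(\varrho^2),\qquad D_x^2G(\cdot,y_0)=w+O(\varrho).$$
We drop the tildes on the variables. For $x,y$ in a fixed bounded part of the rescaled domains, these formulae and \eqref{ae} give
\begin{gather}
\tu(x)+\tv(y)\ge x\cdot y-\sigma,\label{n1}\\
|\tu(x)+\tv(y)-x\cdot y|+|D\tu(x)-y|+|D\tv(y)-x|\le\sigma\quad\text{if }y=\tT x.\label{n2}
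\end{gather}
Where both $x$ and $\tT x$ lie in this bounded set, we also have
\begin{equation}\label{n3}
|D^2\tu-\tilde w|\le\sigma\,dx,\qquad|\det\tilde w_a-1|+\big||\det D\tT|-1\big|\le\sigma,
\end{equation}
and consequently $\Delta\tu\ge n-C\sigma$. The same holds for $\tv$. Here $\sigma$, assumed small, is a constant times the sum of $M^3r$ and the oscillations of $f,f^*$ over the corresponding regions. Condition \eqref{det} is used only in \eqref{n3}.

\begin{lem}\label{blow}
Let $r_j\to0$ and $x_j\in\bO$. Suppose that either

(a) $\dist(x_j,\partial\Om)\ge r_j^{1/2}$, or

(b) $x_j\in\partial\Om$ and $\partial\Om,\partial\Om^*\in C^{1,\alpha}$.

\noindent Then along a subsequence there are frames $(r_j,\Lambda_j)$ at $x_j$, with $M_j=r_j^{-o(1)}$, in which
$$\tu\to\tfrac12|x|^2,\qquad\tv\to\tfrac12|y|^2,\qquad\tT,\,\tT^{-1}\to{\rm id}$$
uniformly on bounded sets, and the sets $\{\tu\le t\}$ stay bounded for each $t$. In case (a) the rescaled domains exhaust $\RR^n$. In case (b) both have inner normal $e_n$ at the origin.
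\end{lem}

\noindent{\bf Proof.} We omit the index $j$ and call the base point $x_0$. By Lemma \ref{diam} and \eqref{beta}, $K(y_0,r^2)$ has diameter at most $r^{1-o(1)}$ and contains a ball of radius $r^{1+o(1)}$. It is convex in the coordinates $Q(\cdot,y_0,z_0)$, which we normalize affinely to agree with $x-x_0$ to first order. Ignoring \eqref{det} for the moment, choose $\Lambda$ so that its John ellipsoid is a translate of $r\Lambda B_1$. Then $M=r^{-o(1)}$.

On rescaled sets of size $r^{-o(1)}$, the errors in \eqref{tay} tend to zero, and $y_0$-segments and $x_0$-segments are straight up to $o(1)$. By (i) and invariance of domain, $T(\partial\Om)=\partial\Om^*$. So in case (a), using \eqref{beta}, both rescaled domains exhaust $\RR^n$. In case (b) they converge along a subsequence, locally in $C^1$, to half-spaces.

The set $\{\tu\le1\}$ lies in $B_C$, and $\{\tu\le C\}$ contains a ball of radius $\frac12$. By Lemma \ref{four} and \eqref{tay}, $|x\cdot y|\le C$ when $\tu(x)\le C$ and $\tv(y)\le1$. Hence $\{\tv\le1\}\subset B_C$. By \eqref{power}, for each fixed $t\ge1$ and large $j$,
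$$\{\tu\le t\},\ \{\tv\le t\}\subset B_{Ct^{1-\delta}}.$$
If $\tv(y)=t$ and $x=\tT^{-1}y$, then $\tu(x)\le Ct$. So \eqref{n2} gives $t\le Ct^{1-\delta}|y|+o(1)$, that is, $|y|\ge ct^\delta$. Following segments from the origin, we deduce that $\tv<t$ in the part of its domain inside $B_{ct^\delta}$. The same holds for $\tu$.

Thus $\{\tu\le1\}$ and $\{\tv\le1\}$ both have measure comparable to $1$. By Lemma \ref{vol}, $|\det\Lambda|\approx1$, and we achieve \eqref{det} by multiplying $\Lambda$ by a factor comparable to $1$. The same inclusions show that $\tT,\tT^{-1}$, and hence $D\tu,D\tv$, are uniformly bounded on bounded sets.

Along a subsequence, $\tu,\tv$ therefore converge to non-negative functions $u_\infty,v_\infty$ on the closed limit domains $D,D^*$, with $u_\infty(x)+v_\infty(y)\ge x\cdot y$. Equality holds on the limit of the graphs of $\tT$. This limit projects onto $D$ and $D^*$, and by \eqref{mass} and \eqref{det} it carries a measure whose marginals are Lebesgue measure on $D$ and $D^*$. Hence $u_\infty$ is convex and $Du_\infty$ pushes the first marginal to the second.

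Moreover $u_\infty$ vanishes only at the origin. For if $u_\infty(x)=0$, then Lemma \ref{four} gives $|x\cdot y|\le Cv_\infty(y)$ on $D^*$. Since $v_\infty(ty)=o(t)$ by \eqref{power}, we get $x=0$.

In case (b) write $D=\{x\cdot\nu\ge0\}$ and $D^*=\{y\cdot\nu^*\ge0\}$. If $\nu\cdot\nu^*\le0$, then $x=-\nu^*$ lies in $D$, and $u_\infty(x)\le x\cdot y\le0$ for some $y\in D^*$, which is impossible. So $\nu\cdot\nu^*>0$, and after a fixed unimodular change of $\Lambda$ we have $\nu=\nu^*=e_n$. The even reflections of $u_\infty,v_\infty$ are then Legendre transforms of one another on $\RR^n$, with measure preserving gradients.

In both cases we have an entire Aleksandrov solution of $\det D^2u_\infty=1$. By the theorem of J\"orgens, Calabi and Pogorelov, every such convex function is a quadratic polynomial \cite[Chapter 4]{F}. A further unimodular change makes it $\frac12|x|^2$. In case (b) this change can be taken to preserve the half-spaces, because $u_\infty$ is even in $x_n$. Finally, in case (b) both normals at the origin tend to $e_n$, and unimodular changes tending to the identity make them equal to $e_n$.\qed

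\medskip
\noindent{\bf 4.2 Sobolev regularity.} We prove Theorem \ref{main}(ii) by a covering argument in the manner of Caffarelli \cite{C1}. Put $\omega=\tr w$, regarded as a measure on $\Om$, and
$$S_h(x)=S(Tx,h),\qquad a(x,h)=\omega(S_h(x))/|S_h(x)|.$$
By Lemma \ref{four} there is $C_1\ge2$ such that $x'\in S_{C_1h}(x)$ whenever $h'\le2h$ and $S_{h'}(x')$ meets $S_h(x)$. So any family of sections of bounded height has a disjoint subfamily whose enlargements $S_{C_1h}$ cover all the centres. With doubling, this gives the usual differentiation theorem. As $h\to0$ along a dyadic sequence, $a(x,h)\to\tr w_a(x)$ almost everywhere, while $\limsup a(x,h)=\infty$ almost everywhere for the singular part of $\omega$.

We claim that for $\ep>0$, $h\le h(\ep)$ and $\dist(x,\partial\Om)\ge h^{1/4}$, there is a number $\tau\in(0,h^{-\ep}]$ such that
\begin{equation}\label{gr}
|\omega-\tau\,dx|\big(S_{C_1h}(x)\big)\le\ep\tau|S_h(x)|.
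\end{equation}
It suffices to check this along the subsequences of Lemma \ref{blow}(a), with $h=r^2$. There $\tr\tilde w\to n\,dx$ weakly and $\det\tilde w_a\to1$ locally uniformly. Hence the non-negative measures $\tr\tilde w-n(\det\tilde w_a)^{1/n}dx$ tend to zero on bounded sets. So the singular parts tend to zero, and $\tr\tilde w_a\to n$ in $L^1_{\rm loc}$. By the case of equality in the arithmetic-geometric mean inequality, $\tilde w_a$ tends to the identity in measure, and therefore in $L^1_{\rm loc}$. Scaling back gives \eqref{gr} with $\tau=\tr(\Lambda^{-t}\Lambda^{-1})$.

Let $\LL_t$ be the union of $\{\tr w_a>t\}$ with a fixed null set carrying the singular part of $\omega$. Fix $N\ge2$ and $\ep\le1/(2N)$, and let $t$ be large. If $\dist(x,\partial\Om)\ge t^{-N/4}$, then \eqref{gr} gives $a(x,t^{-N})\le t$. For $\omega$-almost every such $x\in\LL_{4t}$, there is thus a first height $h=2^{-i}t^{-N}$ with $a(x,h)>t$. As $a(x,2h)\le t$, the corresponding $\tau$ satisfies $\tau\le2t$. Consequently
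$$\omega\big(\LL_{4t}\cap S_{C_1h}(x)\big)\le4\ep t|S_h(x)|,\qquad\omega\big(\LL_{t/4}\cap S_h(x)\big)\ge\tfrac34t|S_h(x)|.$$

The strip $\{\dist(\cdot,\partial\Om)<d\}$ is covered by the interiors of $Cd^{1-n}$ sets of diameter $Cd$ to which \eqref{trace} applies. By (i), its $\omega$-measure is at most $Cd^\delta$. Summing over a disjoint subfamily of the sections above, we obtain
$$\omega(\LL_{4t})\le6\ep\,\omega(\LL_{t/4})+Ct^{-N\delta/4}\quad\text{for all large }t.$$
Given $p$, choose $N\ge4p/\delta$, and then $\ep$ so that also $6\ep\,16^p\le\frac12$. Iteration shows that $t^p\omega(\LL_t)$ is bounded. Hence $\omega$ has no singular part and $\tr w_a\in L^p(\Om)$. Since $w\ge0$, we have $u\in W^{2,p}(\Om)$, and (ii) is proved.

\medskip
\noindent{\bf 4.3 H\"older regularity.} Let $f,f^*$ be $C^\alpha$. We call a frame \emph{interior} if both rescaled domains contain $B_1$. When the boundaries are $C^{1,\alpha}$, we call it a \emph{boundary frame} if $x_0\in\partial\Om$ and both rescaled domains have inner normal $e_n$ at the origin. In $B_1$ we may take
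$$\sigma=CM^3r^\alpha.$$
For a boundary frame, both boundaries are then graphs over $\{x_n=0\}$ in $B_1$, with slope at most $\sigma$. The \emph{excess} of a frame is
$$e=\min_l\Big(\sup_{B_1}\big|\tu-\tfrac12|x|^2-l\cdot x\big|+\sup_{B_1}\big|\tv-\tfrac12|y-l|^2\big|\Big).$$
The suprema are taken within the domains, and for a boundary frame we require $l_n=0$.

The next lemma is a small perturbation result in the spirit of Savin \cite{S}. We use duality in place of a Harnack inequality.

\begin{lem}\label{flat}
There are small constants $\theta,\ep_0>0$ with the following property. If an interior or boundary frame $(r,\Lambda)$ has $e\le\ep\le\ep_0$ and $\sigma\le\ep_0\ep$, then there is a frame $(\theta r,\Lambda N)$ of the same kind at $x_0$, with $|N-I|\le C\ep$, whose excess is at most $\theta^\alpha\ep$.
\end{lem}

\noindent{\bf Proof.} It suffices to prove the conclusion along a subsequence of any sequence of frames with $\ep\to0$ and $\sigma/\ep\to0$. Since $\tv(0)=0$, we have $|l|^2\le2\ep$. If $x$ and $\tT x$ lie in $B_1$, then \eqref{n2} gives $\frac12|x+l-\tT x|^2\le\ep+\sigma$. Starting from $\tT0=0$, continuity shows that $|\tT x-x|\le C\sqrt\ep$ in $B_{7/8}$. The same holds for $\tT^{-1}$. In $B_{3/4}$ define
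$$\phi(x)=\ep^{-1}\big(\tu(x)-\tfrac12|x|^2-l\cdot x\big),\qquad\phi^*(x)=\ep^{-1}\big(\tv(x+l)-\tfrac12|x|^2\big).$$
These functions are bounded by $1$. By \eqref{n1}--\eqref{n3}, they satisfy $\Delta\phi,\Delta\phi^*\ge-o(1)$ and
\begin{equation}\label{pm}
\phi+\phi^*\ge-o(1),\qquad\phi(x)+\phi^*(\tT x-l)\le o(1).
\end{equation}

For a boundary frame, \eqref{n2} gives $D_n\tu,D_n\tv\ge-2\sigma$. Hence $D_n\phi,D_n\phi^*\ge-o(1)$ on $\{x_n=\sigma\}$. In this case we replace $\phi$ by $\phi(x',|x_n|+\sigma)$, and similarly $\phi^*$. As their gradients are $O(1/\ep)$, this changes them by $o(1)$ on their original domains, and \eqref{pm} persists.

In both cases, $\phi$ and $\phi^*$ become subharmonic in $B_{2/3}$ after adding $o(1)(|x|^2+|x_n|)$. Along a subsequence they converge in $L^1_{\rm loc}$ to subharmonic functions $\phi_\infty,\phi_\infty^*$, with $\phi_\infty+\phi^*_\infty\ge0$. Integrate the second inequality of \eqref{pm} against a non-negative test function, and change variables in its second term. Since $\tT-l$ tends uniformly to the identity and its Jacobian tends uniformly to $1$, we get $\phi_\infty+\phi_\infty^*\le0$. Hence $\phi_\infty=-\phi_\infty^*$ is harmonic.

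The mean value inequality now gives $\phi\le\phi_\infty+o(1)$ and $\phi^*\le-\phi_\infty+o(1)$ uniformly in $B_{1/2}$. With the first inequality of \eqref{pm}, both sequences converge uniformly there. In particular $\phi_\infty(0)=0$.

Put
$$l_1=l+\ep D\phi_\infty(0),\qquad N=\exp\big(-\tfrac\ep2D^2\phi_\infty(0)\big).$$
Then $\det N=1$. For a boundary frame $\phi_\infty$ is even in $x_n$, so $l_1\cdot e_n=0$ and $N$ preserves both $\{x_n=0\}$ and the direction $e_n$. By Taylor's formula for $\phi_\infty$, in $B_{2\theta}$ we have
$$\big|\tu-\tfrac12|N^{-1}x|^2-l_1\cdot x\big|+\big|\tv-\tfrac12|N(y-l_1)|^2\big|\le C(n)\theta^3\ep+o(\ep).$$
The frame $(\theta r,\Lambda N)$, with the vector $Nl_1/\theta$, therefore has excess at most $C(n)\theta\ep+o(\ep)$. We conclude by fixing $\theta$ with $C(n)\theta\le\frac12\theta^\alpha$.\qed

\medskip
Decreasing $\ep_0$ if necessary, we can iterate Lemma \ref{flat} from any interior or boundary frame satisfying
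\begin{equation}\label{start}
e\le\ep\le\ep_0,\qquad 8\sigma\le\ep_0\ep.
\end{equation}
Indeed the $i$-th matrix $N$ is within $C\ep\theta^{i\alpha}$ of the identity. So $M$ at most doubles, and at the $i$-th step $\sigma$ is at most $8\theta^{i\alpha}$ times its initial value. The matrices $\Lambda$ converge at the rate $\theta^{i\alpha}$ to some $\Lambda_\infty$. In the original variables, the gradients at $x_0$ of the approximating polynomials converge at the rate $\theta^{i(1+\alpha)}$, and their limit must be $D_xG(x_0,y_0)=0$. The same applies to the dual, so that
\begin{equation}\label{exp}
\begin{aligned}
\big|G(x,y_0)-\tfrac12|\Lambda_\infty^{-1}(x-x_0)|^2\big|&\le C_M\,\ep r^{-\alpha}|x-x_0|^{2+\alpha},\\
\big|G^*(x_0,y)-\tfrac12|\Lambda_\infty^tE_0(y-y_0)|^2\big|&\le C_M\,\ep r^{-\alpha}|y-y_0|^{2+\alpha}
\end{aligned}
\end{equation}
for $|x-x_0|,|y-y_0|\le r/C_M$. Here $C_M$ depends also on $M$.

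We can now prove Theorem \ref{main}(iii). By Lemma \ref{blow}, for each sufficiently small $r$, every point at distance at least $r^{1/2}$ from $\partial\Om$ has an interior frame with $M\le r^{-\alpha/6}$ and $e\le\ep_0$. Then $\sigma\le Cr^{\alpha/2}$, so \eqref{start} holds with $\ep=\ep_0$. Thus \eqref{exp} holds uniformly on compact subsets of $\Om$, and $u\in C^{2,\alpha}_{\rm loc}(\Om)$. By \eqref{ae}, $u$ is an elliptic solution.

Suppose that the boundaries are $C^{1,\alpha}$. The same argument, with Lemma \ref{blow}(b) and one fixed $r$, gives \eqref{exp} uniformly for $x_0\in\partial\Om$. With Lemma \ref{four} it follows that $|Tx-Tx_0|\approx|x-x_0|$ for such $x_0$. Therefore $\dist(Tx,\partial\Om^*)\approx\dist(x,\partial\Om)$.

Let $x_1\in\Om$ be at a small distance $d$ from its nearest boundary point $x_0$. Take the frame at $x_1$ with $r=cd$ and $\Lambda=(1+O(d^\alpha))\Lambda_\infty(x_0)$, the scalar factor being fixed by \eqref{det}. For small $c$ it is an interior frame, with $M\le C$. The function $G(\cdot,Tx_1)-G(\cdot,y_0)=m_{y_0}-m_{Tx_1}$ has second derivatives $O(d)$, and similarly for the dual. So \eqref{exp} at $x_0$ gives, in $B_1$,
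$$\tu=\tfrac12|x|^2+l\cdot x+O(d^\alpha),\qquad\tv=\tfrac12|y|^2+l^*\cdot y+O(d^\alpha)$$
for some vectors $l,l^*$. From $\tu\ge0$ we get $|l|^2\le Cd^\alpha$. From \eqref{n1} with $y=x$ we get $|l+l^*|\le Cd^\alpha$. Thus \eqref{start} holds with $\ep$ a large fixed multiple of $d^\alpha$.

Consequently there is a quadratic polynomial $q_{x_1}$ such that
\begin{equation}\label{camp}
|u-q_{x_1}|\le C|x-x_1|^{2+\alpha}
\end{equation}
in $B_{cd}(x_1)$, with $C$ independent of $d$. On this ball $q_{x_1}$ differs by $O(d^{2+\alpha})$ from the corresponding polynomial $q_{x_0}$. Outside the ball their difference is therefore $O(|x-x_1|^{2+\alpha})$, and \eqref{camp} extends to all $x\in\bO$.

We have now established \eqref{camp} uniformly for every $x_1\in\bO$. By Campanato's characterization of H\"older spaces, $u\in C^{2,\alpha}(\bO)$. Finally, by (i) and \eqref{ae}, $Tu$ is a $C^{1,\alpha}$ diffeomorphism from $\bO$ onto $\bO^*$. This completes the proof of Theorem \ref{main}.

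\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, Functions of Bounded Variation and Free Discontinuity Problems, Oxford University Press, 2000.

\bibitem{C1} L.A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. \textbf{131} (1990), 135--150.

\bibitem{C2} L.A. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. \textbf{45} (1992), 1141--1151.

\bibitem{C3} L.A. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. \textbf{144} (1996), 453--496.

\bibitem{CLW} S. Chen, J. Liu and X.-J. Wang, \emph{Global regularity for the Monge-Amp\`ere equation with natural boundary condition}, Ann. of Math. \textbf{194} (2021), 745--793.

\bibitem{CFT} T.C. Collins, B. Firester and F. Tong, \emph{Optimal regularity of optimal transport and degenerations of convex cones}, arXiv:2609.37847.

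\bibitem{CT} T.C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, arXiv:2507.05395.

\bibitem{F} A. Figalli, The Monge-Amp\`ere Equation and Its Applications, European Mathematical Society, 2017.

\bibitem{FKM} A. Figalli, Y.-H. Kim and R.J. McCann, \emph{H\"older continuity and injectivity of optimal maps}, Arch. Ration. Mech. Anal. \textbf{209} (2013), 747--795.

\bibitem{GK} N. Guillen and J. Kitagawa, \emph{Pointwise estimates and regularity in geometric optics and other generated Jacobian equations}, Comm. Pure Appl. Math. \textbf{70} (2017), 1146--1220.

\bibitem{HW} Y. Hong and F. Wang, \emph{Boundary $C^{2,\gamma}$ regularity for optimal transport potentials under the A3s MTW condition}, arXiv:2611.24027.

\bibitem{JLLS} F. Jiang, J. Liu, J. Lu and C. Sun, \emph{Global regularities for the Dirichlet problem of Monge-Amp\`ere type equations}, arXiv:2611.32891.

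\bibitem{JT} F. Jiang and N.S. Trudinger, \emph{On the second boundary value problem for Monge-Amp\`ere type equations and geometric optics}, Arch. Ration. Mech. Anal. \textbf{229} (2018), 547--567.

\bibitem{KM} Y.-H. Kim and R.J. McCann, \emph{Continuity, curvature, and the general covariance of optimal transportation}, J. Eur. Math. Soc. \textbf{12} (2010), 1009--1040.

\bibitem{LWW} Li, Wang and Wang, \emph{Global regularity in optimal transportation under the A3w condition}, preprint, 2026, as cited in \cite{JLLS}.

\bibitem{LTW} J. Liu, N.S. Trudinger and X.-J. Wang, \emph{Interior $C^{2,\alpha}$ regularity for potential functions in optimal transportation}, Comm. Partial Differential Equations \textbf{35} (2010), 165--184.

\bibitem{Lo} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. \textbf{202} (2009), 241--283.

\bibitem{MTW} X.-N. Ma, N.S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. \textbf{177} (2005), 151--183.

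\bibitem{R1} C. Rankin, \emph{Strict $g$-convexity for generated Jacobian equations with applications to global regularity}, SIAM J. Math. Anal. \textbf{55} (2023), 5685--5714.

\bibitem{R2} C. Rankin, \emph{First and second derivative H\"older estimates for generated Jacobian equations}, arXiv:2204.07917.

\bibitem{S} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{T1} N.S. Trudinger, \emph{On the local theory of prescribed Jacobian equations}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1663--1681.

\bibitem{T2} N.S. Trudinger, \emph{On the local theory of prescribed Jacobian equations revisited}, Math. Eng. \textbf{3} (2021); arXiv version of November 2020.

\end{thebibliography}
\end{document}
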